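\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\br}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Handle slides and categorification at every level]{Handle slides and a categorification of quantum invariants at every level}
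\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every level $k$ we construct a finite dimensional graded homology of closed spin 3-manifolds containing links. Its Euler characteristic is the $U(2)$ Witten--Reshetikhin--Turaev invariant, which for homology spheres is the $SU(2)$ invariant. The construction localizes a geometric model of Khovanov homology at the curve $x^2=y^{2k+2}+y^k$. In this localization the symmetric part of a cable is invariant under handle slides.
\end{abstract}
\maketitle

\section{Introduction}

The Witten--Reshetikhin--Turaev invariants \cite{W,RT} are computed by coloring a surgery link with an element $\omega$ which, at a root of unity, is invariant under handle slides. Since the work of Crane--Frenkel \cite{CF} and Khovanov \cite{Kh}, it has been a central problem to realize these invariants as Euler characteristics. Cooper and Krushkal \cite{CoK} lifted $\omega$, at the two lowest levels, to objects which are invariant under handle slides modulo a categorified Jones--Wenzl projector. They found that the Verdier quotient by the projector vanishes. The quotient they used instead is not triangulated, and it does not provide homology groups. In this paper we construct such groups at all levels, even as well as odd.

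\begin{theorem}\label{main}
Let $k\ge 1$, $r=k+2$ and $\zeta=e^{2\pi i/r}$. Let $M$ be a closed connected spin 3-manifold, $\Gamma\subset M$ an oriented link (possibly empty), and $h\in H_1(M;\Z)$. There is a finite dimensional complex vector space $H_k(M,\Gamma;h)$, graded by $\Z/2\times\Z/r$, with the following properties.
\begin{enumerate}
\item Up to an overall shift of grading, its isomorphism class is an invariant of $(M,\Gamma,h)$.
\item Up to a root of unity, $\sum(-1)^i\zeta^j\dim H_k^{i,j}$ is the level $k$ invariant $Z_k(M,\Gamma;h)$ of the group $U(2)$, defined in \eqref{Z}. If $M$ is an integral homology sphere, this is the $SU(2)$ invariant $\tau_r(M,\Gamma)$.
\item $H_k$ is multiplicative under connected sum, $H_k(S^3)=\C$, and $H_k(S^1\times S^2;0)\cong\bigwedge^*\C^k$.
\end{enumerate}
\end{theorem}

When $k$ is even, $\tau_r(M)$ is an explicit linear combination of these Euler characteristics for every $M$ (Lemma \ref{su2}).

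Here is an outline of the construction. The Khovanov complex of a link with $N$ components spreads out to a complex on the $N$th power of a curve, with one point $y$ for each component. A spectral curve $C$, given by $x^2=c(y)$, makes this complex a module over an exterior algebra on one generator. We localize by killing the free modules. An unknot encircling some strands then acts as a rank one sheaf $\II$ of degree zero on $C$. If we take $n$ parallel copies of the unknot, integrate over their points and keep the symmetric part, we obtain
$$\Sym^nR\Gamma(C,\II).$$
Once $n$ is at least the genus of $C$, this vanishes unless $\II$ is trivial. This is the categorical form of the killing property of $\omega$, and it gives invariance under handle slides. The construction works for every non-square monic polynomial $c$ of even degree at least four. The choice $c=y^{2k+2}+y^k$ has a symmetry of order $r$, which supplies the second grading.

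Other approaches address different parts of the problem. Hopfological algebra \cite{Kh2} gives colored link homologies at prime roots of unity \cite{QRSW}. Rozansky \cite{Ro} treats links in $S^1\times S^2$. The Kirby color of \cite{HRW}, an infinite limit of symmetric powers, is invariant under handle slides at generic $q$ and gives the 4-manifold invariants of \cite{MWW}. Physical predictions for a homology of 3-manifolds appear in \cite{GPPV}.

Several of our ingredients are known. The tangle kernels are those of Cautis--Kamnitzer \cite{CK1,CK4}, with braid relations from \cite{BR}. The variables $y$ are the link splitting parameters of \cite{BS,CK4,GH}, and the action on cables follows \cite{GLW}. Away from the branch points of $C$ our localization behaves like Lee's deformation \cite{Lee}. Plane curves are used to deform link homology in \cite{OR}. Cyclic symmetries of wild Hitchin systems are related to modular categories in \cite{DGNPY}. Line bundles on powers of an elliptic curve are attached to surgery links in \cite{GKMP}.

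Section \ref{quantum} recalls the quantum invariants and rewrites $\omega$ as a complete symmetric function. Section \ref{tangles} sets up tangle kernels over a curve. Section \ref{localization} defines the localization and extends it over infinity. Section \ref{cables} defines the homology. Section \ref{slides} proves invariance and computes the Euler characteristic.

\section{Quantum invariants and the magic element}\label{quantum}

Write $\zeta^s=e^{2\pi is/r}$, and write $\doteq$ for equality up to a root of unity.

\subsection{Surgery formulas}
We use the Kauffman bracket at $A=\zeta^{-1/4}$. Let $V=w+w^{-1}$ be minus the core of the annulus, and put $V_j=w^j+w^{j-2}+\dots+w^{-j}$. Up to sign, $V_j$ is the closure of the $j$th Jones--Wenzl projector. On the unknot it has the value $[j+1]=\sin((j+1)\pi/r)/\sin(\pi/r)$.

By \cite{Ka}, $M$ is surgery on an oriented link $L=K_1\cup\dots\cup K_b$ with even framings, in such a way that the spin structure extends over the trace. Let $Q$ be the linking matrix. Put $\Gamma$ in the complement of $L$, give it even framings and the color $V$, and let $\lambda_i=\lk(K_i,\Gamma)$. Represent $h$ by a vector in $\Z^b$, using meridians. Introduce a variable $z$ and define a multilinear bracket by
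$$\br{V_{j_1}z^{u_1},\dots,V_{j_b}z^{u_b}}=\langle L(V_{j_1},\dots,V_{j_b})\cup\Gamma\rangle\;\zeta^{\,uQu/4+u\cdot(\lambda/2-h)}.$$
The magic element and the invariant for $U(2)=(SU(2)\times U(1))/\pm1$ are
\begin{equation}\label{Z}
\omega=\sum_{j=0}^k\ \sum_{\substack{u\in\Z/2r\\ u\equiv j\ (2)}}[j+1]V_jz^u,\qquad
Z_k(h)=\Big(\frac{\sin(\pi/r)}{r}\Big)^b\br{\omega,\dots,\omega}.
\end{equation}
Up to a root of unity, the $SU(2)$ invariant is
$$\tau_r=\big(\sqrt{2/r}\,\sin(\pi/r)\big)^b\sum_j\prod_i[j_i+1]\,\langle L(V_{j_1},\dots,V_{j_b})\cup\Gamma\rangle .$$

Multiples of $V_{k+1}$ have bracket zero. By the symmetry principle \cite{KM,Li}, replacing $(j_i,u_i)$ by $(k-j_i,u_i+r)$ multiplies $\br{\cdot}$ by
\begin{equation}\label{symmetry}
(-1)^{(Q(j+u))_i}.
\end{equation}
Indeed $V_k$ contributes $e^{-2\pi ikQ_{ii}/4}(-1)^{(Qj)_i+\lambda_i}$, and $z^r$ contributes $e^{2\pi irQ_{ii}/4}(-1)^{(Qu)_i+\lambda_i}$.

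\begin{lemma}\label{su2}
Let $G(h)=(2r)^{-b/2}\sum_{u\bmod 2r}\zeta^{uQu/4+u\cdot(\lambda/2-h)}$. Then
$$\tau_r\,G(h)=\sum_d\zeta^{dQd/4+d\cdot(\lambda/2-h)}\,Z_k(h-Qd/2),$$
where $d$ runs over the vectors in $\{0,1\}^b$ with $Qd$ even. For an integral homology sphere, $Z_k\doteq\tau_r$. If $k$ is even and $\Gamma$ is empty, then $G(h)\ne0$ for some $h$.
\end{lemma}

\begin{proof}
The left side is the sum \eqref{Z} without the condition $u\equiv j$. Sort its terms by $d=j+u\bmod 2$. By \eqref{symmetry} they cancel unless $Qd$ is even. In that case substitute $u+d$ for $u$. If $Q$ is unimodular, then $d=0$, and completing the square shows that $G(h)$ is a root of unity. If $r$ is even and $\lambda=0$, the sum of $G(h)$ over $h\bmod r$ is positive.
\end{proof}

\subsection{The magic element as a symmetric function}
In plethystic notation, with $w,z,\zeta$ as letters, let
$$\varpi=h_k\Big[\frac{\zeta^{-1/2}zV}{1-\zeta}+\frac{1+z^2}{1-\zeta^{-1}}\Big].$$
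Here $h_k$ is the complete symmetric function. Only power sums of degree less than $r$ occur, so the denominators are nonzero.

\begin{lemma}\label{magic}
$\br{\varpi,\dots,\varpi}\doteq Z_k(h)$.
\end{lemma}

\begin{proof}
Both $\omega$ and $\varpi$ are even in $(V,z)$. By \eqref{symmetry}, the bracket of even colors depends only on their values at the points
$$w=\zeta^{(j+1)/2},\qquad z=\zeta^{u/2},\qquad 0\le j\le k,\quad u\equiv j\ (2),$$
taken modulo $(j,u)\sim(k-j,u+r)$. The element $\omega$ vanishes except at $(0,0)$, where its value is $r^2/(2\sin^2(\pi/r))$.

At each of these points, $\zeta^{-3/2}zw^{\pm1}$ are distinct $r$th roots of unity. Call them $\zeta^{-\alpha},\zeta^{-\alpha'}$ with $1\le\alpha'<\alpha\le r$. Then $\varpi=\zeta^kh_k[X]$, where
$$X=\frac{\zeta^{-\alpha}-1}{1-\zeta}+\frac{\zeta^{-\alpha'}-\zeta^{3-\alpha-\alpha'}}{1-\zeta}.$$
We may subtract from $X$ the sum of all $r$th roots of unity. If $\alpha\ge3$, this gives
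$$-\sum_{i=\alpha+1}^r\zeta^{-i}-\sum_{i=\alpha'+1}^{\alpha'+\alpha-3}\zeta^{-i}.$$
This is the negative of an alphabet with $k-1$ letters, so $h_k[X]=0$. The remaining case $\alpha=2$ is the point $(0,0)$. There we obtain $\zeta^{-1}-\sum_{i=3}^r\zeta^{-i}$, and so $\varpi=\prod_{i=2}^{r-1}(1-\zeta^{-i})=r/(1-\zeta^{-1})$. The ratio of this value to that of $\omega$ is $\doteq\sin(\pi/r)/r$.
\end{proof}

\section{Categorification of tangles over a curve}\label{tangles}

We work over $\C$. Functors and fiber products are derived.

Let $I$ be a finite set of labels and $B$ a smooth variety. A \emph{family of discs} is a formal scheme $\mathcal X\to B$ with sections $y_a$, $a\in I$, which locally on $B$ is the completion of a smooth family of curves along these sections. Fix a rank two bundle $E$ on $\mathcal X$. On $B$ we have the line bundles
$$\Omega_a=y_a^*\Omega_{\mathcal X/B},\qquad \dd_{ab}=y_a^*\OO(y_b),\qquad \dd_{aa}=\Omega_a^{-1}.$$
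For now, fractional powers of these and of $\det y_a^*E$ are formal symbols. We compare two objects only when their symbols differ by integral powers. Section \ref{twist} gives the symbols a meaning.

\subsection{Spaces and kernels}
Diagrams are unoriented, have the blackboard framing, and are read upwards. Each component carries a label. Cut a link diagram by horizontal levels into strips, each containing one cup, cap or crossing. To a level with labels $a_1,\dots,a_n$ attach the iterated $\PP$-bundle $Y\to B$ of chains of lattices
$$E=L_0\supset L_1\supset\dots\supset L_n,$$
where $\ell_i=L_{i-1}/L_i$ is a line bundle on the section $y_{a_i}$. Put
$$\bb_i=\ell_i\otimes(\det y_{a_i}^*L_{i-1})^{-1/2},\qquad
\det y_{a_i}^*L_{i-1}=\det y_{a_i}^*E\otimes\prod_{l<i}\dd_{a_la_i}^{-1}.$$
Thus $\bb_i^{-2}$ is the relative canonical bundle of the $i$th $\PP$-bundle.

Each label $a$ occurs on a level an even number $2m_a$ of times. The lattice $L_n(\sum m_ay_a)$ defines a map $Y\to G$. Here $G$ is the Quot scheme of sublattices of $E(m\sum y_a)$ having the same colength as $E$, for some large $m$. It is formally smooth over $B$. A \emph{kernel} is an object of $D^b\Coh(Y\times_GY')$, and kernels compose by convolution.

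Suppose $a_i=a_{i+1}=a$. The divisor $X=\{L_{i+1}=L_{i-1}(-y_a)\}$ has normal bundle $\bb_i^{-2}\Omega_a^{-1}$. It is a $\PP$-bundle over the level with these two strands deleted. The cup $\cup$ and the cap $\cap$ both have the kernel
$$\OO_X\otimes\bb_i^{-1}\Omega_a^{-1/4}.$$

For a crossing with labels $a,b$, let $W$ parametrize pairs of chains which differ only in $L_i$, with the two labels exchanged. When $y_a$ and $y_b$ vary independently, $W$ is the blow-up of $Y$ along $\{y_a=y_b,\ L_{i+1}=L_{i-1}(-y_a)\}$. The divisor $y_a=y_b$ in $W$ is then $P+P'$, where $P$ is exceptional and $P'=\{L_i=L_i'\}$. In general $W$ and its line bundles are pulled back from this case. The two crossings have the kernels
$$T^+=\OO_W\otimes\dd_{ab}^{1/4},\qquad T^-=\OO_W(P)\otimes\dd_{ab}^{-1/4}.$$
The first is the crossing which is positive for upward strands. When all points coincide these are, up to conventions, the kernels of \cite{CK1}, whose link homology is Khovanov homology.

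Suppose $I=I_1\sqcup I_2$ and the sections in $I_1$ are disjoint from those in $I_2$. Then the mixed $\dd_{ab}$ are canonically trivial, and all spaces and kernels are products of those for the two subdiagrams. We call this \emph{factorization}.

\begin{proposition}\label{reid}
The moves of framed isotopy induce isomorphisms of kernels. These are natural in $(\mathcal X,E)$ and compatible with base change and factorization. A negative curl contributes $\Omega_a^{3/4}[1]$. For equal labels there is an exact triangle
\begin{equation}\label{skein}
\cup\cap\otimes\,\Omega_a^{1/4}\to T^+\to 1\otimes\Omega_a^{-1/4},
\end{equation}
whose connecting map is called the \emph{saddle}. Moreover $\bb_{i+1}\cong T^-\bb_iT^-$.
\end{proposition}

\begin{proof}
Let the points first vary independently. The map which sends a chain to $L_n$ is a smooth base change of the Grothendieck--Springer resolution of $\mathfrak{gl}_n$. By \cite{BR}, $\OO_W$ is invertible, and both sides of the braid relation are the structure sheaf of the closure of the graph of the permutation. The inverse of $\OO_W$ is its adjoint $\OO_W(P)$. We normalize these isomorphisms to be the identity where the points are distinct, which makes them canonical. Since they are isomorphisms of sheaves, they also hold on the derived fiber product over $G$. They pull back to any $B$.

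Distant strips commute. The cup and cap in a zigzag meet transversally in the diagonal, where $\bb_i^{-1}\bb_{i+1}^{-1}=\Omega_a^{1/2}$. On $W$, the map $\ell_{i+1}\to\ell_i'$ vanishes exactly on $P'$. Hence
\begin{equation}\label{bern}
\bb_i'=\bb_{i+1}(P')\otimes\dd_{ab}^{-1/2}.
\end{equation}
Since $\OO(P+P')=\dd_{ab}$, this gives $\bb_iT^-=T^+\bb_{i+1}$. When a strand is moved across a cup or a cap, the correspondences on both sides are copies of $W$, with $P$ and $P'$ exchanged. Equation \eqref{bern} identifies their line bundles.

For equal labels $W=P\cup P'$, and the sequence $0\to\OO_P(-P')\to\OO_W\to\OO_{P'}\to0$ gives \eqref{skein}. Finally, the pullback of $\cup$ to $W$ has two cohomology sheaves. They lie on the $\PP\times\PP$-bundle $P$ and have bidegrees $(-1,0)$ and $(0,-1)$. Only the second survives the pushforward. The excess intersection formula then gives $T^+\cup=\cup\otimes\Omega_a^{3/4}[1]$.
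\end{proof}

\begin{lemma}\label{rigid}
Let $B$ be projective. Consider a tangle obtained from a crossingless tangle without circles by composing with braids on both sides. Its kernel has only scalar endomorphisms. The space of maps containing a nested $m$-fold saddle is one dimensional.
\end{lemma}

\begin{proof}
Up to invertible kernels, the kernel is a line bundle on a smooth connected projective subvariety of $Y\times Y'$. This proves the first claim. The left adjoint of $\cup$ is $\cap\otimes\Omega_a^{1/2}[1]$. The saddle is a unit multiple of the unit of this adjunction, because \eqref{skein} splits on no fiber. Adjunction reduces the second claim to the first.
\end{proof}

\subsection{Encircling}\label{encircling}
Suppose $E$ has a distinguished section $1$. Let $J=T_j^-\cdots T_1^-T_1^-\cdots T_j^-$ take a strand labeled $a$ once around the first $j$ strands. Insert the map $1\colon\OO\to\ell_1$ in the middle of $J$. By Proposition \ref{reid} we obtain a map
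$$J\to\ell_{j+1}\otimes\prod_{l\le j}\dd_{a_la}^{1/2}.$$
The kernel $\cap\,\ell_{j+1}\cup$ is the cohomology on $\PP$ of a complex with two cohomology sheaves, $\OO(-1)$ and $\OO(1)$. The first is acyclic. So for a circle around the first $j$ strands we obtain a map
\begin{equation}\label{bead}
\cap J\cup\;\longrightarrow\; y_a^*L_j\otimes\prod_{l\le j}\dd_{a_la}^{1/2}\otimes\Omega_a^{1/2}[1].
\end{equation}
By Lemma \ref{rigid}, these maps commute up to scalars with braiding the first $j$ strands or the remaining strands.

A saddle joining this circle to the next strand on the right becomes a map $y_a^*L_j\to\ell_{j+1}$. This map is natural in $L_j$, so it is a multiple of the quotient map. The multiple is nowhere zero: by \eqref{skein} the cone is a curled strand tensored with a line bundle, which is an invertible kernel.

\section{Localization}\label{localization}

Let $\Lambda=\C[\theta]$ be the exterior algebra on a generator of degree $-1$. For a bounded complex $N$ of $\Lambda$-modules put
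$$N^{\mathrm{loc}}=\big(N(\!(\beta)\!),\,d+\beta\theta\big),\qquad\deg\beta=2.$$
We regard this as a $\Z/2$-graded complex. The functor kills free $\Lambda$-modules and commutes with pushforward. It is monoidal when $\theta$ acts on tensor products as a sum. Thus we localize the coefficients of the link homology.

Fix a traceless Higgs field $\phi\in\operatorname{End}(E)\otimes\Omega_{\mathcal X/B}$. It defines the covector $\xi\mapsto\Res\tr(\phi\xi)$ on $G$ at the point $E$. The natural Hochschild--Kostant--Rosenberg isomorphism \cite[Proposition 4.4]{BN} turns this covector into a function $\theta$ of degree $-1$ on the loop space $B\times_GB$. By naturality, $\theta$ is additive under factorization.

For a link diagram $D$, let $p\colon Z_D\to B$ be the fiber product of the correspondences $X$ and $W$ of its strips. Let $\LL$ be the product of their line bundles, tensored with $\Omega_a^{-1/2}[-1]$ for each component. With this normalization a saddle merging two components has degree zero. The scheme $Z_D$ is quasi-smooth and maps to $B\times_GB$, so $\LL$ is a $\Lambda$-module.

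If $\phi$ preserves every lattice at a point of $Z_D$, then it has an eigenvalue on each $\ell_i$. The eigenvalues on the two legs of a cup or cap are opposite. Let $Z^\natural$ be the closed set of such points at which, in addition, each strand keeps its eigenvalue through every crossing.

\begin{lemma}\label{support}
The complex $\LL^{\mathrm{loc}}$ is acyclic off $Z^\natural$. This remains true, with the conditions imposed on and above a level $Y$, if the part of $D$ below that level is replaced by any object of $D^b\Coh(Y\times_GB)$.
\end{lemma}

\begin{proof}
The linear part of $\theta$ is a functional on the obstruction space of $Z_D$. Where it is nonzero, $\theta$ can be taken as one of the generators of a local Koszul model, so $\LL$ is free over $\Lambda$. The same argument applies relative to the lower part of the diagram. It remains to find an obstruction class on which $\theta$ is nonzero.

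A tangent vector to a level $Y$ gives an obstruction class. The value of $\theta$ on it is the pairing of $\phi$ with its image in $TG$. An element $\xi\in\operatorname{End}(L_i)$ moves the lattices after $L_i$, and gives the value $\Res\tr(\phi\xi)$. If these values all vanish, then $\phi$ preserves $L_i$, by residue duality.

Now let all lattices be preserved. A strand can change its eigenvalue at a crossing only if $y_a=y_b$, $L_i=L_i'$, and the two eigenvalues $x_1,x_2$ differ. This is a node of the fiber of $W$, so a motion $(v_a,v_b)$ of the two points with $v_a\ne v_b$ gives an obstruction class. Lift the motion separately to the levels below and above. Up to a common sign, the two lifts pair with $\phi$ to give $x_1v_a+x_2v_b$ and $x_1v_b+x_2v_a$. The value of $\theta$ is their difference, which is nonzero.
\end{proof}

\subsection{The curve}\label{curve}
Let $c(y)$ be monic of degree $2g+2$, with $g\ge1$, and not a square. Let $\pi\colon C\to\PP$ be the double cover $x^2=c(y)$. It is integral, of arithmetic genus $g$, with two smooth points $\infty_\pm$ over $\infty$. Over $\mathbb A^1$ take
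$$E=\pi_*\OO_C=\OO\cdot1\oplus\OO\cdot x,\qquad\phi=x\,dy.$$
The section $1$ generates $E$ under $\phi$. By Lemma \ref{support}, the maps of section \ref{encircling} therefore become isomorphisms after localization.

The field $\phi$ has a pole at infinity, which we remove by rescaling. Put $s=1/y$. Choose a smooth projective birational model $B_I\to(\PP)^I$, an isomorphism over $\mathbb A^I$, on which each ideal $(s_a-s_b,s_a^{g+3})$ at $y_a=y_b=\infty$ becomes invertible. Choose it equivariantly for all symmetries. Let $\ee_{ab}$ be the divisor of this ideal, and $\infty_a$ the divisor $y_a=\infty$. Put $\ee_{aa}=(g+3)\infty_a$.

At a point of $B_I$, call a label $a$ \emph{far} if $y_a=\infty$. Two far labels belong to the same \emph{cluster} if $(y_b-y_a)y_a^{g+1}$ is finite. On the cluster of $a$ use the coordinate and basis
$$\tilde y=(y-y_a)\,y_a^{g+1},\qquad 1,\ \ x\,y_a^{-g-1}.$$
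Another label in the same cluster gives an invertible affine change of coordinate and an invertible diagonal change of basis. So the family of discs, $E$ and $\phi$ extend over $B_I$, with distinct clusters on disjoint discs. At far points $\phi$ has the eigenvalues $\pm d\tilde y$.

Let $\Delta_{ab}$ be the diagonal in $(\PP)^I$, and let $\OO(\Delta_{aa})$ be the tangent bundle of the $a$th factor. The sections $y_a-y_b$, $dy$ and $1\wedge x$ give
\begin{equation}\label{divisors}
\dd_{ab}=\OO(\Delta_{ab}-\ee_{ab})\cong\OO(\infty_a+\infty_b-\ee_{ab}),\qquad\det y_a^*E\cong\dd_{aa}.
\end{equation}

\begin{lemma}\label{kunneth}
Over $B_I$, the function $\theta$ is additive under composition of loops. In particular, the localized complex of a split union is the tensor product.
\end{lemma}

\begin{proof}
It suffices to find a function $S$ on the formal neighborhood of $E$ in $G$, defined over all of $B_I$, which vanishes at $E$ and has differential $\phi$ there. Then $\theta$ is induced by $S$ on loop spaces, and this map is a homomorphism.

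The Cauchy kernel $dy'/(y-y')$ extends a principal part of $\OO$, or of $\operatorname{Hom}(\OO\cdot x,\OO\cdot1)$, to a rational section. This operation stays regular at the boundary. Indeed, let $y'$ and $y$ lie in the clusters of $a$ and $b$. In the frames above, the two kernels are
$$y_a^{-g-1}\,\frac{d\tilde y'}{y-y'}\qquad\text{and}\qquad y_b^{-g-1}\,\frac{d\tilde y'}{y-y'},$$
where the scaling factor is omitted for a finite label. They are regular if the clusters differ. They are the Cauchy kernel in $\tilde y$ if the clusters agree.

Every lattice infinitesimally close to $E$ is uniquely of the form $n_+\,d\,n_-E$. Here $n_\pm$ are unipotent triangular and $d$ is diagonal. The entries of $n_+-1$ and $d-1$ are the above extensions of principal parts, and the entry of $n_--1$ is a principal part. The parametrization is an isomorphism because it is one on tangent spaces. Let $S$ be the pairing of $\phi$ with these principal parts.
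\end{proof}

From now on all framings are even, and distinct components have distinct labels unless we restrict to a diagonal. We write $\lk(K,K)$ for the framing.

At an unramified point of $\pi$, choose one eigenvalue of $\phi$; at infinity choose $+d\tilde y$. A point of $Z^\natural$ then orients the corresponding component, upwards wherever the chosen eigenvalue occurs.

\begin{lemma}\label{abelian}
Over the locus where all $y_a$ are unramified, $(p_*\LL)^{\mathrm{loc}}$ is, \'etale locally, a direct sum over the orientations $o$ of $D$. The summand of $o$ is
$$\prod_{a,b}\dd_{ab}^{\lk(o_a,o_b)/4}$$
in even degree. These identifications exist over any \'etale open subset of $(\PP)^I$ on which eigenvalues have been chosen. They are compatible with factorization.
\end{lemma}

\begin{proof}
The decomposition is Lemma \ref{support}. For one circle, $\LL^{\mathrm{loc}}$ is the Koszul complex on $\PP$ of a section vanishing at the two eigenlines. So \eqref{bead} identifies the result with $y_a^*E$, and its summands with the eigenlines. Lemma \ref{kunneth} gives the claim for unlinks. The eigenvalue trivializes $\Omega_a$, so adding two curls of the same sign is consistent with the formula.

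Consider the maps $\OO_W\to\OO_W(P)$ and $\OO_W(P)\to\OO_W(P+P')$. If the two strands are parallel for $o$, then $Z^\natural$ avoids $P$, so the first map is an isomorphism on this summand. If they are antiparallel, then $Z^\natural$ avoids $P'$, so the second is. In both cases, changing a negative crossing to a positive one multiplies the summand by $\dd_{ab}^{1/2}$. Every link is related to an unlink with curls by crossing changes.
\end{proof}

\subsection{The twist at infinity}\label{twist}
A \emph{twist} $t$ assigns to each oriented component $K$ a number $t(K)$ such that
$$t(-K)=-t(K),\qquad t(K)\equiv\tfrac12\lk(K,D)\pmod{\Z}.$$
Near a point of $Z^\natural$ consider the divisor
$$\Theta=\tfrac14\sum_{a,b}\lk(o_a,o_b)\,\ee_{ab}+\sum_at(o_a)\,\infty_a,$$
where the sums run over the far labels. These local expressions agree on overlaps.

Use \eqref{divisors} to regard all formal symbols as rational divisors on the boundary. The crossing changes in Lemma \ref{abelian} show that the fractional part of $\LL$ is $\prod\dd_{ab}^{\lk(a,b)/4}$. Adding $\Theta$ gives $\sum_a(\frac12\lk(o_a,D)+t(o_a))\infty_a$, which is integral. So $\LL(\Theta)$ is a shifted line bundle on the formal completion of $Z_D$ along $Z^\natural$.

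\begin{definition}
Let $\LL(\Theta)_\natural$ be the local cohomology complex of $\LL(\Theta)$ along $Z^\natural$, and put
$$F(D,t)=\big(p_*\LL(\Theta)_\natural\big)^{\mathrm{loc}}.$$
\end{definition}

This construction commutes with base change. By Lemma \ref{support}, it is unchanged if $Z^\natural$ is enlarged to a closed set on which $\Theta$ is still defined.

A morphism between the kernels of a strip without closed components acts on $F$. To see this, push forward to the space in which the strip is replaced by $Y\times_GY'$. Both $\theta$ and the orientations are already defined on that space. Thus isotopies act on $F$. So does a saddle which merges components $a$ and $b$, over the diagonal $y_a=y_b$, provided the new twist is the sum of the two old ones. Indeed $\ee_{ab}$ restricts to $\ee_{aa}$ and linking numbers are bilinear, so the two divisors $\Theta$ agree on the support of the target.

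For $c=y^{2k+2}+y^k$ we have $g=k$. The curve then has the automorphism
$$\gamma\colon(x,y)\mapsto(\zeta^{-1}x,\zeta y),$$
which preserves $\phi$ and fixes $\infty_\pm$. It acts on all of our constructions. On fractional line bundles we use the corresponding fractional powers of $\zeta$, so $\gamma^r$ acts by a scalar. For other curves, statements about $\gamma$ are to be ignored.

\begin{proposition}\label{structure}
The complex $F(D,t)$ is the pullback of a perfect $\Z/2$-graded complex $\bar F(D,t)$ on $(\PP)^I$, independent of the model $B_I$.
\begin{enumerate}
\item Let $I=I_1\sqcup I_2$. Consider the open set where the points of $I_1$ are finite, and those of $I_2$ are unramified and distinct from those of $I_1$. There $\bar F$ is the product of the complex for $I_1$ and $\pi_*\mathcal N$. Here $\mathcal N$ is a line bundle on an open subset of $C^{I_2}$, given on the sheet $o$ by
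$$\OO\Big(\tfrac14\sum_{a,b\in I_2}\lk(o_a,o_b)\Delta_{ab}+\sum_{a\in I_2}t(o_a)\infty_a\Big).$$
\item If $K$ has the label $a$, then
$$\bar F(D,t)|_{y_a=\infty}\cong\bigoplus_{o=\pm K}\bar F\big(D\smallsetminus K,\ t+\tfrac12\lk(\cdot,o)\big)\otimes\zeta^{\lk(o,o)/4+t(o)}.$$
\end{enumerate}
Both statements are compatible with isotopies and saddles.
\end{proposition}

\begin{proof}
Factorization, Lemma \ref{abelian} and \eqref{divisors} give the formula in (1) for $F$. Such open sets cover $(\PP)^I$, and the formula is pulled back from $(\PP)^I$. Since $\OO_{B_I}$ pushes forward to $\OO$, we may take $\bar F$ to be the pushforward of $F$.

For (2), restrict to a resolution of the strict transform of $\{y_a=\infty\}$. There the ideal defining $\ee_{ab}$ becomes $(s_b)$. So $a$ forms a cluster by itself everywhere, and $\ee_{ab}$ restricts to $\infty_b$. Apply factorization. The stated character is the fiber of $\mathcal N$ at infinity.
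\end{proof}

\section{Cables}\label{cables}

Replace each component $K_i$ of an oriented link by $n_i$ parallel copies. Give them distinct labels and equal twists. Let $\GG_n$ be the group with generators $\sigma_1,\dots,\sigma_{n-1}$, subject only to the commutation of distant generators. It maps onto $S_n$.

\subsection{The action on a cable}\label{action}
Fix a component and an index $l$. At each level $s$, let $\Xi_s$ be the braid which crosses strands $l$ and $l+1$ in every passage of this cable. Use $T^+$ on upward passages and $T^-$ on downward ones. If $\Pi_s$ is the cabled strip between two levels, an isotopy gives $\Pi_s\Xi_{s-1}\cong\Xi_s\Pi_s$. By Lemma \ref{rigid} this isomorphism is unique up to a scalar. The first and last levels are empty. So the composite is an automorphism $\sigma_l$ of $\bar F$, which covers the transposition of the two labels.

Consider the locus in $C^I$ where these two points coincide. There $\sigma_l$ acts on $\mathcal N$ by a function. This function is an eigenvalue of an endomorphism of a coherent sheaf on a projective variety, so it is constant. We normalize $\sigma_l$ so that the constant is $1$.

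By Lemma \ref{rigid}, each of the following statements holds up to a scalar. The scalar is $1$, as one sees on $\mathcal N$ where parallel strands coincide.
\begin{enumerate}
\item The $\sigma_l$ define an action of $\prod\GG_{n_i}$, which commutes with $\gamma$ and with cabled isotopies.
\item The action is compatible with factorization, with Proposition \ref{structure}(2), and with the maps \eqref{bead} for other components.
\item Slide an $m$-strand cable $K$ over the last $m$ strands of a cable $U$, by an $m$-fold saddle. This map intertwines the action of $\sigma_l^K(\sigma^U_{l'})^{\pm1}$ on the source with that of $\sigma_l^K$ on the target. Here $l'$ indexes the matching pair of strands of $U$. The map commutes with the generators for all strands not involved in the slide.
\end{enumerate}
The same argument shows that the action on $\mathcal N$ factors through $\prod S_{n_i}$. We do not claim this for the action on $\bar F$.

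\begin{definition}\label{homology}
Let $L,\Gamma,h$ be as in section \ref{quantum}, and choose $n_i\ge g$. Cable $K_i$ with $n_i$ strands, and put
$$t(K_i)=h_i-\tfrac12(Qn+\lambda)_i.$$
Restrict $\bar F$ to $y=0$ for the labels of $\Gamma$, whose twists then play no role. Take cohomology over $(\PP)^{\sum n_i}$. The \emph{homology} $H(L,\Gamma;n,h)$ is the space of invariants in the semisimplification of the resulting $\prod\GG_{n_i}$-module.
\end{definition}

This space is finite dimensional. It is graded by parity and by the eigenvalues of $\gamma$.

We call the components of $L$ \emph{integrated} and those of $\Gamma$ \emph{fixed}. In the proofs we also allow fixed components to be cabled. We then keep their groups $\GG_m$, and regard $H$ as a semisimple module over them.

\section{Handle slides}\label{slides}

\subsection{Unknotted components}
Let $U$ be a $0$-framed unknot, cabled with $n$ strands. Arrange its strands as $n$ circles, one above another, around the first $j$ strands of a level $Y$.

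Place all other labels at given finite points. Replace the part of the diagram below the circles by an object $\mathcal P\in D^b\Coh(Y\times_GB)$. The space $Y\times_GB$ is formed for the other labels only, so it is a projective derived scheme.

\begin{lemma}\label{circles}
Let $\mathcal P$ be the residue field of a chain. If $\phi$ does not preserve the chain, the resulting complex on $(\PP)^n$ is acyclic. Otherwise its cohomology sheaf is $(\pi_*\II)^{\boxtimes n}\otimes H_{\mathcal P}$. Here $H_{\mathcal P}$ is the localized homology with the circles omitted, and
$$\II=L_j\big((\tfrac j2+t)\infty_++(\tfrac j2-t)\infty_-\big),\qquad t=t(U),$$
is a rank one torsion free sheaf of degree zero on $C$. The group $\GG_n$ acts by permuting the factors.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{support}. In the other case $L_j$ is an ideal of colength $j$ in $\OO_C$. Apply \eqref{bead} to each circle. The factors $\dd_{a_la}^{1/2}$ contribute $\frac j2\infty_a$. The circles have zero linking numbers with each other, so $\Theta$ contributes $\pm t$ on the two eigenlines at infinity.

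Where all points are distinct, factorization shows that $\sigma_l$ is the transposition, composed with automorphisms of the individual circles which preserve the orientation summands. So it differs from the transposition by a rational function on $C^n$. This function is independent of $\mathcal P$ and of the other points. It preserves $\II^{\boxtimes n}$, so it is integral over $\OO_{C^n}$ and hence constant. It equals $1$ by our normalization.
\end{proof}

\begin{lemma}\label{devissage}
Let $\mathcal Y$ be a projective derived scheme with bounded structure sheaf. Let $\Psi$ be a linear cohomological functor from $D^b\Coh(\mathcal Y)$ to finite dimensional vector spaces. If $\Psi$ vanishes on all shifts of residue fields of closed points, then $\Psi=0$.
\end{lemma}

\begin{proof}
Induct on the dimension of the support. It is enough to consider $\OO_Z(m)$, for $Z$ integral of positive dimension. By induction, every nonzero section of $\OO_Z(1)$ gives an isomorphism $\Psi(\OO_Z(m-1))\to\Psi(\OO_Z(m))$. These sections form a space of dimension at least two. The determinant therefore vanishes on some nonzero section, unless both spaces are zero.
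\end{proof}

Return to the full link. Let $\bar H$ denote its cohomology before any invariants are taken. A \emph{step} is one of two maps, each of which uses up the last strand of $U$:
\begin{itemize}
\item restrict to a diagonal and merge this strand into another strand by a saddle;
\item restrict this strand to infinity and project to one orientation.
\end{itemize}
An endomorphism $\epsilon$ of a finite dimensional space has a canonical summand on which it is invertible. We call it the $\epsilon$-\emph{part}.

\begin{proposition}\label{key}
Let $U$ be a $0$-framed unknot with $n$ strands.
\begin{enumerate}
\item If $U$ is integrated, all composition factors of $\bar H$ under $\GG_n$ are representations of $S_n$.
\item Let $U$ be integrated, and let $f\colon\bar H\to\bar H'$ be the map of a cabled slide over $U$, or a restriction step. Suppose that $n'\ge g$ strands remain. Let $\epsilon\in\C[\GG_n]$ and $\epsilon'\in\C[\GG_{n'}]$ lift the symmetrizers. Then $f$ induces an isomorphism from the $\epsilon$-part to the $\epsilon'$-part.
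\item If $U$ is fixed, identify its circles with tensor factors by \eqref{bead}. The differences between the $\sigma_l$ and the transpositions of these factors generate a nilpotent ideal in the algebra generated by both.
\end{enumerate}
\end{proposition}

\begin{proof}
Each assertion says that a certain complex is acyclic. In (2) it is the cone of the induced map. In (1) and (3) it is the $\epsilon$-part, for an arbitrary element $\epsilon$ of the ideal in question. Taking $\epsilon$-parts is exact and commutes with pushforward and restriction. So we may integrate over the labels of $U$ only, and check acyclicity on each fiber over the remaining labels.

Proposition \ref{structure}(2) removes the labels at infinity, at the cost of changing the twist. If a sliding strand is at infinity, its saddle becomes a restriction step. Indeed, by factorization and section \ref{encircling}, it is the projection onto one eigenline. So we may assume that the remaining labels are finite and that $f$ is a composite of steps.

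The complex in question is now an exact functor of the lower part $\mathcal P$ of the diagram. By Lemma \ref{devissage} we may take $\mathcal P$ to be a residue field. Lemma \ref{circles} then gives (3). It also gives a spectral sequence
$$H^*(C,\II)^{\otimes n}\otimes H_{\mathcal P}\ \Longrightarrow\ \bar H,$$
on whose initial page $\GG_n$ acts by permutations. This proves (1).

The $\epsilon$-part of the initial page is $\Sym^nH^*(C,\II)\otimes H_{\mathcal P}$, taken in the graded sense. Suppose $\II\not\cong\OO_C$. Since $C$ is integral and $\II$ has degree zero, $H^0(\II)=0$ and $\dim H^1(\II)=g-1$. The symmetric power therefore vanishes for $n\ge g$.

Suppose $\II$ is trivial, with generator $v$. The symmetric power is then
\begin{equation}\label{exterior}
\bigoplus_{i=0}^g v^{n-i}\textstyle\bigwedge^iH^1(C,\II).
\end{equation}
Each step removes one factor $v$. A restriction step evaluates it at $\infty_\pm$, where it is nonzero. By section \ref{encircling}, a saddle applies to $H_{\mathcal P}$ the map induced by $v\colon\OO\to\ell_{j+1}$. This section is nowhere zero on $Z^\natural$, because $v$ generates $L_j$ over $\OO_C$. So it induces an isomorphism, by Lemma \ref{support}. Every step is thus an isomorphism on the symmetric part of the initial page, which proves (2).
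\end{proof}

\begin{theorem}\label{slide}
Let $U$ be an integrated $0$-framed unknot with $n$ strands.
\begin{enumerate}
\item Slide a component with $m\le n-g$ strands over $U$. Add the twists, and replace $n$ by $n-m$. This does not change $H$, including its grading.
\item Suppose $n>g$ and let $o=\pm U$. Replace $n$ by $n-1$ and $t$ by $t+\frac12\lk(\cdot,o)$. This changes $H$ only by the shift $\zeta^{t(o)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use Mostow's theorem \cite{Mo}: every reductive subgroup of a complex linear algebraic group lies in a Levi factor. Restriction to a Levi factor determines the semisimplification of a module. Its invariants are the invariants of the semisimplification.

For (1), let $K$ be the sliding component. Its group $\GG_m$ acts on $\bar H$ through $K$, on $\bar H$ through the last $m$ strands of $U$, and on $\bar H'$. Take the Zariski closure of these three actions together with the map to $S_m$, and choose a Levi factor $R_K$. In the same way choose a Levi factor $R'$ for the actions of $\GG_{n-m}$ on $\bar H$ and $\bar H'$.

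The images of $R_K$ and $R'$ in the closure of $\GG_n$ commute. They therefore lie in a single Levi factor $R$, and $R\cong S_n$ by Proposition \ref{key}(1). Averaging over $R$ and over $R'$ is given by elements of the group algebras which lift the symmetrizers. By Proposition \ref{key}(2), $f$ restricts to an isomorphism
$$\bar H^R\to(\bar H')^{R'}.$$
On the left, the action of $R_K$ through $U$ is trivial. By section \ref{action}(3), the isomorphism is therefore equivariant for $R_K$ acting through $K$. It is also equivariant for the other components. This proves (1). The proof of (2) is the same, without $R_K$.
\end{proof}

In terms of Definition \ref{homology}, move (2) either preserves $h$ or subtracts from it the column of $Q$ belonging to $U$. Reversing the orientation of a component changes nothing except the name of $h$: its sign on that component changes, and a multiple of the corresponding column is added. A slide of $K$ over a coherently oriented $U$ replaces $h_K$ by $h_K+h_U$. So all these moves preserve the class of $h$ in $H_1(M)$.

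\begin{proposition}\label{hopf}
The Hopf link with both framings zero has one dimensional homology.
\end{proposition}

\begin{proof}
Call the components $K$ and $U$. By Theorem \ref{slide}(2) we may assume that $K$ has $g$ strands and that $t(U)=g/2$. Integrate over the $n\ge g$ labels of $U$, and take the $\epsilon$-part for a lift $\epsilon$ of the symmetrizer. This gives a complex $\mathcal K$ on $(\PP)^g$.

The sheaves which occur in the proof of Proposition \ref{key} are now $\II=I_Z(g\infty_+)$. Here $Z\subset C$ has length $g$; it consists of the ideal $L_j$ together with the strands at infinity. A nonconstant function on $C$ with a pole only at $\infty_+$ has a pole of order at least $g+1$. So $\II$ is trivial only for $Z=g\infty_+$. Hence $\mathcal K$ is supported at $(\infty,\dots,\infty)$, on the corresponding sheet of $C^g$.

Let $Z$ vary in a neighborhood of this point of $C^g$. By Proposition \ref{structure}(1), $\bar F$ has a single cohomology sheaf there. Up to a line bundle from $C^g$, it is $\big(\pi_*\OO_C(g\infty_+-Z)\big)^{\boxtimes n}$. The divisor $g\infty_+$ is nonspecial, so the Abel map is \'etale there. Consequently $R\Gamma(C,\OO_C(g\infty_+-Z))$ is a complex $\OO\to\OO^g$ given by local coordinates on $\Sym^gC$. Its $n$th symmetric power is the Koszul complex of these coordinates.

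Thus $\mathcal K$ is a line bundle on the fiber of $C^g\to\Sym^gC$ over $g\infty_+$. The group $\GG_g$ acts semilinearly. By our normalization it acts trivially on the fiber at the closed point. So its composition factors are those of the coinvariant algebra of $S_g$, which is the regular representation. The trivial representation occurs exactly once.
\end{proof}

\subsection{Spin manifolds}\label{spin}
We now prove parts (1) and (3) of Theorem \ref{main}. Gradings are taken up to a shift. By Lemma \ref{kunneth}, $H$ is multiplicative under split union. By Proposition \ref{hopf}, we may therefore add or remove split $0$-framed Hopf links, which we call \emph{Hopf pairs}.

Let $K$ be any component. Put a Hopf pair next to a crossing of $K$. Slide one strand of the crossing over one member of the pair. The other member becomes a meridian of that strand. Sliding the second strand over this meridian changes the crossing, and changes the framing by $\pm2$. So, by slides over Hopf pairs, $K$ can be made a $0$-framed unknot.

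The members of the pairs remain $0$-framed unknots, and they may be given as many strands as we wish. Any isotopy in the sphere obtained by surgery on the pairs is a sequence of slides over them. We may therefore unknot $K$, apply either move of Theorem \ref{slide} to it, and return. It follows that $H$ is independent of $n$, depends only on the class of $h$, and is invariant under all handle slides. In particular it is invariant under isotopy of $\Gamma$ in $M$. Changing the even framing of $\Gamma$ only shifts the grading.

Let $L$ and $L'$ be two even presentations of the same spin manifold $M$. Let $L^*\subset M$ be the framed link dual to $L'$, moved into the complement of $L\cup\Gamma$. Then $A=L\cup L^*$ presents $S^3$. It is even, because the two spin structures on $M$ agree. Let $\mu$ consist of $0$-framed meridians of $L^*$. We simplify $A\cup\mu\cup\Gamma$ in two ways.

Slides over $\mu$ unlink and unknot $L^*$ and make its framings zero. This leaves $L\cup\Gamma$ together with Hopf pairs. On the other hand, in the sphere obtained by surgery on $A$, the link $\mu$ is $L'$. Slides over $A$ move $\mu\cup\Gamma$ into a small ball. Both processes carry $h$ to itself. Hence
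$$H(L,\Gamma;h)\cong H(A)\otimes H(L',\Gamma;h).$$
Apply this formula to the empty presentation of $S^3$ and the presentation $A$. It gives $\C\cong H(A')\otimes H(A)$ for some link $A'$. So $H(A)$ is one dimensional, and $H$ is an invariant.

We define $H_k$ to be this invariant for $c=y^{2k+2}+y^k$. Multiplicativity under connected sum follows from multiplicativity under split union. For the $0$-framed unknot with $h=0$, \eqref{exterior} gives $\bigwedge^*H^1(C,\OO_C)$.

\subsection{Relation to the magic element}
It remains to compute the Euler characteristic, which is the supertrace of $\gamma$. For a permutation $\varrho$, let $p_\varrho$ be the product of the power sums given by its cycle lengths.

\begin{lemma}\label{schur}
Suppose that all components are fixed and are cabled with $m_i$ strands. Let $\sigma\in\prod\GG_{m_i}$ have image $(\varrho_i)\in\prod S_{m_i}$. The supertrace of $\gamma\sigma$ on $\bar H$ is the Kauffman bracket with the colors $p_{\varrho_i}[\zeta^{-1/2}V]$.
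\end{lemma}

\begin{proof}
Localization does not change supertraces. At $y=0$ the line $\Omega_a$ has the character $\zeta=A^{-4}$. So \eqref{skein} is the Kauffman relation, and each normalized strand contributes $\zeta^{-1/2}V$. This proves the case $\sigma=1$.

Now consider one component $K$ with $m$ strands. We claim that all composition factors under $\GG_m$ are representations of $S_m$. We also claim that the multiplicity space of the partition $\nu$, as a virtual module over $\gamma$ and the other groups, is the combination of the cables $K^{m-2i}$ given by the Schur function $s_\nu[\zeta^{-1/2}V]$. Applying these claims to each component in turn proves the lemma.

Add Hopf pairs and make $K$ a $0$-framed unknot, as in section \ref{spin}. Choose the data so that, after the slides, the pairs have the same twists and numbers of strands for all the cables $K^{m-2i}$. Before the slides, their numbers of strands then differ by even amounts. Two moves of Theorem \ref{slide}(2) with opposite orientations preserve the twist, and their shifts cancel. So the pairs contribute the same graded line for every $i$. By Theorem \ref{slide}(1), it suffices to prove the claims when $K$ is a $0$-framed unknot, with integrated components present.

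In that case \eqref{bead} replaces the cable by $\mathcal V^{\otimes m}$, where $\mathcal V=L_j|_{y=0}\otimes\prod_{l\le j}\dd_{a_la}^{1/2}$. By Proposition \ref{key}(3), we may replace the action of $\GG_m$ by the permutation action, which commutes with the other groups. The bundle $\mathcal V$ has rank two, and $\det\mathcal V=\det E|_{y=0}$ is the character $\zeta^{-1}$. The claims now follow from Schur--Weyl duality and the Clebsch--Gordan rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Take $n_i=k$ for all $i$. Let $\sigma\in\prod\GG_k$ have image $\varrho$. All cycles of $\varrho$ have length less than $r$. So the automorphism of $(\PP)^{kb}$ covered by $\gamma\sigma$ has isolated simple fixed points, with all coordinates in $\{0,\infty\}$. Apply the holomorphic Lefschetz formula to the cohomology sheaves of $\bar F$. A cycle of length $l$ contributes the denominator $1-\zeta^l$ at $0$, and $1-\zeta^{-l}$ at $\infty$.

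We compute the supertrace on a fiber by Proposition \ref{structure}(1). A term is given by a $\varrho$-stable division of the strands of $K_i$ into three sets: $m_{0,i}$ strands at $0$, and $m_{\pm,i}$ strands at infinity with the orientation $\pm K_i$. The strands at $0$, together with $\Gamma$, contribute the bracket of Lemma \ref{schur}. On the fiber of $\mathcal N$, the element $\sigma$ acts trivially. The automorphism $\gamma$ acts by
$$\zeta^{vQv/4+t\cdot v},\qquad v=m_+-m_-.$$
Put $u=m_0+2m_-=n-v$, and substitute $t=h-(Qn+\lambda)/2$. Up to a constant, the exponent becomes
$$uQu/4+u\cdot(\lambda/2-h).$$

The supertrace thus depends only on $\varrho$. So the virtual character of $\bar H$ factors through $\prod S_k$, and the Euler characteristic of $H$ is its average over this group. A cycle of length $l$ contributes the $l$th power sum of
$$\frac{\zeta^{-1/2}zV}{1-\zeta}+\frac{1}{1-\zeta^{-1}}+\frac{z^2}{1-\zeta^{-1}},$$
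where $z$ records $u$. The average of $p_\varrho$ over $S_k$ is $h_k$. Hence the Euler characteristic is $\doteq\br{\varpi,\dots,\varpi}$. Lemmas \ref{magic} and \ref{su2} complete the proof.
\end{proof}

\subsection{Summary}
The magic element is categorified by the symmetric part of a cable, integrated over a power of $\PP$. Handle slides act on it by saddle maps, and these become isomorphisms after localization. The resulting homology exists for each curve of section \ref{curve}. For $x^2=y^{2k+2}+y^k$ it categorifies the quantum invariant at level $k$.

We have proved invariance of the relatively graded isomorphism class. We have not constructed absolute gradings, or the maps associated to 4-dimensional cobordisms which are anticipated in \cite{CoK}.

\end{document}
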